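\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\fa}{\mathfrak a}\newcommand{\fz}{\mathfrak z}
\newcommand{\sA}{\mathcal A}\newcommand{\sB}{\mathcal B}\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}\newcommand{\sF}{\mathcal F}\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}\newcommand{\um}{\underline m}\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
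\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Coulomb branches, Toda charts, and cluster asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the hyperk\"ahler geometry at infinity of smooth Coulomb branches at finite coupling, for any gauge group and any Weyl-invariant collection of weights. The metric is complete, has bounded geometry, and is asymptotic to a flat cone of three quarters of its dimension. In the region labelled by a parabolic subgroup it is exponentially close to the folded model conjectured by Bielawski and Foscolo.
\par
The estimates are uniform as the masses separate. They therefore extend Sen's gluing construction of dihedral ALF spaces to all dimensions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Coulomb branch of a $3$-dimensional $N=4$ gauge theory is an affine symplectic variety built from combinatorial data. These are a lattice $\Lambda$ of rank $n$, roots $\Delta\subset\Lambda^\vee$ with Weyl group $W$, and a $W$-invariant collection of nonzero weights $\alpha_k\in\Lambda^\vee$, each with a mass. Put $\fa=\Lambda\otimes\R$ and $T=\Hom(\Lambda,\C^*)$. The Coulomb branch is a modification of $(\fa_\C\times T)/W$ along the root and weight hyperplanes. Braverman, Finkelberg, and Nakajima \cite{BFN} constructed it when the $\alpha_k$ come from a representation. Bielawski and Foscolo \cite{BF} allowed arbitrary invariant weights, starting from the hypertoric variety $X$ which they define.

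Choose masses $\um_k\in\R^3$ and a $W$-invariant scalar product $L$ on $\fa$, the inverse gauge coupling. The Coulomb branches $M_\zeta$ with complex masses $\um_k(\zeta)$, $\zeta\in\PP^1$, then form a twistor space \cite[\S8]{BF}, which should define a complete hyperk\"ahler metric. Physics predicts \cite[\S4.1]{BDG} that in generic directions this metric approaches the toric metric \cite{PP} over $\R^3\otimes\fa$ with potential
\begin{equation}\label{GM}
L+\sum_k\frac{\alpha_k\otimes\alpha_k}{2|\alpha_k(x)-\um_k|}-\sum_{\beta>0}\frac{\beta\otimes\beta}{|\beta(x)|}.
\end{equation}
Bielawski and Foscolo \cite[\S12]{BF} conjectured, for smooth $X$, a description of the whole end. It should break into regions labelled by parabolic subgroups $P\subset W$. In each region the metric should be exponentially close to a \emph{folded} model, in which only the roots $\Delta_P$ of $P$ remain nonabelian and the others become flats of multiplicity $-2$. We denote the twistor space of this model by $Y^P$ (\S\ref{folded}). This description is the content of the expectation that Coulomb branches are QALF, that is, higher-dimensional analogues of ALF gravitational instantons.

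We prove the conjecture under the weaker assumption that the Coulomb branch is smooth. Below, $\omega$ denotes a triple of K\"ahler forms.

\begin{theorem*}
Suppose that $M_\zeta$ is smooth for some $\zeta$. For every $L$, a connected component $\sM$ of the space of twistor lines has the following properties.
\begin{enumerate}
\item $\sM$ is a complete hyperk\"ahler manifold of bounded geometry, biholomorphic to $M_\zeta$ whenever $M_\zeta$ is smooth. There is a quasi-isometry $\bx:\sM\to(\R^3\otimes\fa)/W$, which identifies the asymptotic cone of $\sM$ with this flat orbifold. The volume growth is $r^{3n}$.
\item There is $\epsilon_0>0$ with the following property. Let $P\ne W$ be parabolic, let $x$ represent $\bx(p)$, and suppose that
\[
d:=\min_{\beta\notin\Delta_P}|\beta(x)|\ge1/\epsilon_0,\qquad |\beta(x)|\le\epsilon_0d\quad\text{for }\beta\in\Delta_P .
\]
Then the ball of radius $\epsilon_0$ about $p$ admits a local diffeomorphism to the space of twistor lines of $Y^P$, under which
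\[
|\nabla^k(\omega-\omega^P)|\le C_k\,e^{-\epsilon_0d}\qquad\text{for all }k\ge0.
\]
For $P=\{1\}$ the model is the metric \eqref{GM}.
\item Let $y\in\R^3\otimes\fa$ have stabiliser $P\neq W$, and let $\theta<1$. For some $\delta>0$ and all large $R$, a single comparison map is defined on the whole set $\{|\bx-Ry|<\delta R\}$, with error at most $C_ke^{-\theta A(y)R}$, where
\[
A(y)=\min_{\beta\notin\Delta_P}\tfrac12L(\beta^\vee,\beta^\vee)\,|\beta(y)| .
\]
\item The constants in \textup{(1)} and \textup{(2)} are uniform for the masses $s\um_k$, $s\ge1$. Fix $x\in\R^3\otimes\fa$. As $s\to\infty$, these manifolds, based at points over $sx$, converge smoothly to the massless Coulomb branch formed by the roots with $\beta(x)=0$ and the weights with $\alpha_k(x)=\um_k$.
\end{enumerate}
\end{theorem*}

The regions in (2) cover the part of $\sM$ where some root is large (Remark \ref{cover}). The number $A(y)$ is the least action of a monopole-instanton. For the Atiyah--Hitchin metric it is the known rate of decay. Separating the masses is equivalent, up to scale, to letting $L\to\infty$. Hence (4) describes $\sM$ at weak coupling as the metric \eqref{GM} with massless Coulomb branches glued in along the flats. For $n=1$ this is the construction of Sen \cite{Sen}, carried out by Schroers and Singer \cite{SS}. Its extension to higher dimensions was the question behind \cite{BF}.

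Earlier results on the asymptotics in higher rank concern mainly monopoles. For $SU(2)$-monopoles, Bielawski proved exponential estimates in the generic region \cite{B1} and for two clusters \cite{B2}. The method of comparing twistor lines comes from these papers. Kottke and Singer \cite{KS} and Fritzsch, Kottke, and Singer \cite{FKS} studied cluster regions by gluing solutions of the Bogomolny equations. No such equations are available for a general Coulomb branch. The recent existence theorems of Odaka \cite{Od} and of Crooks and Mayrand \cite{CM} give cone metrics, which correspond to $L=0$.

The proof is an induction which builds the metric from infinity inwards. Its main tool is a symplectic embedding of a large open subset of the Coulomb branch of a Levi subgroup into the full Coulomb branch. We call it a \emph{Toda chart}. In these charts the twistor space is an exponentially small regluing of the folded one, and this produces all twistor lines outside a compact set. The compact set is then filled in by a maximum principle.

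\begin{remark}
We work with the Coulomb branch itself. The transverse Hilbert scheme $\Hilb^W_\mu(X)$ of \cite{BF} can differ from it, as Webster \cite{We2} has shown. We prove nothing about singular Coulomb branches or about representations of non-cotangent type.
\end{remark}

\textbf{Plan of the paper.} Sections \ref{alg} and \ref{toda} are algebraic and construct the Toda charts. In \S\ref{tw} we define the twistor spaces and formulate the inductive statement. The twistor lines near infinity are found in \S\ref{inf}, and the remaining ones in \S\ref{fill}. The main theorem is deduced in \S\ref{asym}.

\section{Coulomb branches and monopole operators}\label{alg}

It is convenient to treat the masses as variables $m_j$, indexed by a finite set $J$. Put
\[
\hat\Lambda=\Lambda\oplus\Z^J,\qquad\hat\fa=\hat\Lambda\otimes\R,\qquad\hat T=\Hom(\hat\Lambda,\C^*)=T\times F .
\]
A \emph{datum} $D$ is a root datum on $\Lambda$ together with a finite $W$-invariant multiset of \emph{weights} $\rho=\alpha-m_j\in\hat\Lambda^\vee$, where $0\neq\alpha\in\Lambda^\vee$. Roots and weights are called \emph{charges}. We set $n_\gamma=1$ for a weight and $n_\gamma=-1$ for a root. For $w$ in $\hat\fa_\C$ or in $\R^3\otimes\hat\fa$, the charges vanishing on $w$ form a datum $D_w$ with Weyl group $W_w$. Every such datum equals $D_\nu$ for some $\nu\in\hat\Lambda$.

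We write $(z,t)$ for points of $\hat\fa_\C\times\hat T$, $t^\lambda$ for characters, and $a^\gamma\in\hat T$ for the value of the cocharacter $\gamma$ at $a\in\C^*$. Let $S=\C[\hat\fa_\C]$. Let $\sB$ be the ring of finite sums $f=\sum f_\lambda t^\lambda$ such that
\begin{itemize}
\item[(A)] $f_\lambda\in\prod_\rho\rho^{\langle\rho,\lambda\rangle_+}\cdot S[\Delta^{-1}]$ for all $\lambda\in\hat\Lambda$;
\item[(B)] $f\in S_{(\beta)}[\hat\Lambda]\bigl[(t^{\beta^\vee}-1)/\beta\bigr]$ for all $\beta\in\Delta$.
\end{itemize}
Set $\hat\sA=\sB^W$, $\hat M=\Spec\hat\sA$ and $M=\hat M/\!\!/F$. The \emph{Coulomb branch} $M_m$ is the fibre of $M$ over $m\in\C^J$. For the weights of a representation this is the variety of \cite{BFN}, by \cite[Theorem 5.26]{BFN}; see also \cite{Tel,We2}.

Fix positive roots, and write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of positive coroots. Put $e_\lambda=\prod_\gamma\gamma^{n_\gamma\langle\gamma,\lambda\rangle_+}$. For representations the next statement is in \cite[\S6(i)]{BFN}. Our proof uses wall-crossing operators as in \cite{We1}.

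\begin{proposition}\label{basis}
\textup{(a)} If $\lambda$ is maximal in the support of $f\in\hat\sA$, then $\lambda$ is dominant and $f_\lambda\in e_\lambda S^{W_\lambda}$.

\textup{(b)} For $\lambda$ dominant and $p\in S^{W_\lambda}$ there is $b_{\lambda,p}\in\hat\sA$ supported in $\{\mu\le\lambda\}$, with coefficient $pe_\lambda$ at $\lambda$.
\end{proposition}

\begin{proof}
(a) Let $\beta>0$. On $\lambda+\Z\beta^\vee$ the support is $s_\beta$-invariant and ends at $\lambda$. This part of $f$ is therefore a monomial times a polynomial of degree $\langle\beta,\lambda\rangle\geq0$ in $t^{\beta^\vee}$. By (B), its $i$-th Taylor coefficient at $1$ has a pole of order at most $i$ along $\beta=0$. So $f_\lambda$ has a pole of order at most $\langle\beta,\lambda\rangle$. Now use (A).

(b) For $\eta\in\hat\fa$ define an $S$-module $\sB_\eta$ by replacing the exponents in (A) with $\lfloor\langle\rho,\cdot-\eta\rangle+\frac12\rfloor_+$. Move $\eta$ along a straight line from $\lambda$ to a generic point very close to $\epsilon\lambda$, with $\epsilon>0$ small. Start with $f=p_0t^\lambda\in\sB_\lambda$, where $p_0\in S$, and modify $f$ as follows.
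\begin{itemize}
\item When $\langle\rho,\eta\rangle$ decreases through a point of $\Z+\frac12$, multiply $f$ by $\rho$.
\item When $\langle\beta,\eta\rangle$ passes an integer $i$, with $\beta>0$, replace $f$ by $(f-t^{i\beta^\vee}s_\beta f)/\beta$.
\end{itemize}
Both steps keep $f$ in $\sB_\eta$. For the second, note that the affine reflection $t^{i\beta^\vee}s_\beta$ fixes $\eta$, and acts trivially modulo $\beta$ on the ring in (B).

The support stays in $\eta+\conv W(\lambda-\eta)$. These polytopes grow by homotheties with centre $\lambda$. At a root wall the mirror image of $\lambda$ is a new vertex, so it was not in the support before. Hence the final coefficient at $\lambda$ is $p_0e_\lambda\prod_{\langle\beta,\lambda\rangle>0}\beta$, and no other point of $W\lambda$ occurs.

Finally apply $f\mapsto\sum_ww\bigl(f/\prod_{\beta>0}\beta\bigr)$. This is a composition of operators $(1-s_\beta)/\beta$, so it maps $\sB$ to $\hat\sA$. The coefficient at $\lambda$ becomes $e_\lambda\partial p_0$, where $\partial:S\to S^{W_\lambda}$ is the analogous operator for $W_\lambda$. This operator is surjective.
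\end{proof}

We have $e_\lambda e_\mu=e_{\lambda+\mu}$ on each closed chamber of the arrangement of charges. So the ring of leading terms is finitely generated. Fix finitely many $b_{\lambda,p}$ whose leading terms generate it, including generators of $S^W$. Subtracting leading terms gives:
\begin{equation}\label{reduce}
\parbox{0.85\textwidth}{every $f\in\hat\sA$ is a linear combination of monomials in these generators, each with highest weight $\le$ some point of the support of $f$.}
\end{equation}
In the same way $\hat\sA$ and $\C[M]$ are free over $S^W$, and every $M_m$ is integral.

The varieties $\hat M$ and $M$ are normal, since (A) and (B) define an intersection of normal rings. The form $\Omega=-i\langle dz\wedge d\log t\rangle$ is symplectic in codimension one. Indeed, the local models there are hypertoric varieties and universal centralisers \cite{BFM}. Hence $\Omega$ is symplectic on the smooth locus of $\hat M$, and $m$ is the moment map for $F$.

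Two facts follow directly from (A) and (B).
\begin{itemize}
\item \emph{Twists.} Let $g(z)\in\hat T$ be holomorphic and $W$-equivariant, with $g^{\beta^\vee}=1$ on $\beta=0$. Then $t\mapsto tg(z)$ acts on $\hat M$ over the domain of $g$. For an invariant function $H$, the twist by $\exp dH$ is a Hamiltonian flow.
\item \emph{Localisation.} Where no charge outside $D_w$ vanishes, $\hat M(D_w)$ is the pullback of $\hat M(D)$ by the \'etale map $\hat\fa_\C/W_w\to\hat\fa_\C/W$.
\end{itemize}

Call a point of $\hat M$ \emph{good} if it is smooth and has trivial stabiliser in $F$.

\begin{lemma}\label{good}
$M_m$ is smooth if and only if all points of $\hat M$ over $m$ are good.
\end{lemma}

\begin{proof}
If all these points are good, the symplectic quotient is smooth. Conversely, let $\rho=\alpha-m_j$ have multiplicity $r$. There are two divisors of $M$ over $\rho=0$, with valuations $\min_\lambda\operatorname{ord}_\rho f_\lambda$ and $\min_\lambda(\operatorname{ord}_\rho f_\lambda-r\langle\alpha,\lambda\rangle)$. By (A), the $F$-weight space of $\chi\in\Z^J$ in $\hat\sA$ is $H^0(M,\sO(E_\chi))$. Here $E_\chi$ is a combination of divisors of the second kind, linear in $\chi$. If $M_m$ is smooth, then $M$ is smooth along $M_m$ by flatness. There the $E_\chi$ are Cartier, so $\hat M\to M$ is a principal $F$-bundle.
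\end{proof}

\section{Toda charts}\label{toda}

Let $\nu\in\hat\Lambda$ and $D'=D_\nu$. Objects attached to $D'$ carry a prime. Define a rational symplectic map $\iota:\hat M'\dashrightarrow\hat M$ by
\[
t'=t\prod_{\langle\gamma,\nu\rangle>0}\gamma(z)^{n_\gamma\gamma}.
\]
We shall remove its poles by a small correction. Without weights, maps of this kind are Kostant's embedding of the Toda lattice and its parabolic versions \cite{FKPRW}. The idea of inverting a monopole operator appears in \cite{KWWY}.

Take $\nu$ dominant, and let $\xi$ be the sum of the roots positive on $\nu$. Give $t^\lambda$ the degree $\langle\xi,\lambda\rangle$, and write $f'$ for the top degree part of $f$. Put $b=b_{\nu,1}$, so that $b'=t'^\nu$. Let $f_1,\dots,f_l$ be our generators together with $b^{-1}$. Let $\lambda_a$ be their highest weights, with $-\nu$ for $b^{-1}$.

\begin{lemma}\label{gr}
The associated graded ring of $\hat\sA[b^{-1}]$ is $\hat\sA'$, and it is generated by the $f_a'$.
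\end{lemma}

\begin{proof}
Let $f\in\hat\sA$ and write $f'$ in the variable $t'$. Conditions (A) and (B) along the charges of $D'$ are inherited from $f$. By (A) there is no pole along any other weight. Suppose that $\langle\beta,\nu\rangle>0$. Each $\lambda$ in the support of $f'$ is the top of the support of $f$ on $\lambda+\Z\beta^\vee$. As in Proposition \ref{basis}(a), $\beta^{\langle\beta,\lambda\rangle}f_\lambda$ is regular along $\beta=0$. Hence $f'\in\hat\sA'$.

Conversely, let $\lambda$ be dominant for $D'$ and let $k$ be large. Then $(b_{\lambda+k\nu,p}\,b^{-k})'$ has leading term $pe'_\lambda t'^\lambda$, and such elements span $\hat\sA'$. The last claim follows from \eqref{reduce}.
\end{proof}

For $p\in\hat M'$ put $\|p\|=2+\max|f'_a(p)|$. The identity component of $\hat T^{W'}$ acts on $\hat M'$. For $\tau$ in this torus put
\[
q(\tau)=\max\{|\tau^{-\beta^\vee}|:\langle\beta,\nu\rangle>0\}.
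\]
If there is no such root, then $q=0$ and $\iota$ is an open embedding.

\begin{proposition}\label{chart}
There are $N>0$, an open subset of $\hat M'$, and an $F$-equivariant Poisson open embedding $\Theta$ of this subset into $\hat M$, preserving $m$, with the following properties.
\begin{itemize}
\item[(a)] If $q(\tau)\|p\|^N\le1$, then $\Theta(\tau p)$ is defined and
\[
|\tau^{-\lambda_a}f_a(\Theta(\tau p))-f'_a(p)|\le q(\tau)\|p\|^N .
\]
\item[(b)] Suppose that $|\tau^{-\lambda_a}f_a|\le K$ for all $a$ at a point of $\hat M$, where $K\geq2$ and $q(\tau)K^N\le1$. Then this point is $\Theta(\tau p)$ with $\|p\|\le K+3$.
\item[(c)] Suppose that $q(\tau)\|p\|^N\le1$ and that all charges outside $D'$ have modulus at least $1$ at $p$. Then $\iota(\tau p)=\Theta(\tau\tilde p)$, with $|f'_a(\tilde p)-f'_a(p)|\le q(\tau)\|p\|^N$.
\end{itemize}
\end{proposition}

\begin{proof}
The Rees algebra of $\hat\sA[b^{-1}]$ is generated by $\epsilon$ and the $\epsilon^{\langle\xi,\lambda_a\rangle}f_a$. It defines a Poisson family over the $\epsilon$-line. The fibre over $0$ is $\hat M'$, and the fibre over $1$ is $\{b\ne0\}\subset\hat M$.

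Normalise the bracket by $\{\xi,t^\lambda\}=\langle\xi,\lambda\rangle t^\lambda$, and let $E$ be the grading derivation. The $F$-invariant function $h=b_{\nu,\xi}/b$ has $h'=\xi(z)$. So $E=\{h,\cdot\}$ on the fibre over $0$, and
\[
V=\epsilon^{-1}\bigl(E-\{h,\cdot\}\bigr)
\]
is a regular vector field. It satisfies $V\epsilon=1$, and it preserves $m$ and the bracket. Let $\Theta$ be its flow along $0\le\epsilon\le1$, wherever this exists.

By \eqref{reduce}, $\langle\xi,\lambda_a\rangle f_a-\{h,f_a\}=\sum_Ic_If^I$. Here the monomials have highest weights $\lambda_I\le\lambda_a$, and $d_I=\langle\xi,\lambda_a-\lambda_I\rangle\ge1$. In the coordinates $G_a=\tau^{-\lambda_a}\epsilon^{\langle\xi,\lambda_a\rangle}f_a$ the flow is
\[
\frac{dG_a}{d\epsilon}=\sum_Ic_I\,\epsilon^{d_I-1}\,\tau^{\lambda_I-\lambda_a}\,G^I .
\]
If $q(\tau)\le1$, then $|\tau^{\lambda_I-\lambda_a}|\le q(\tau)$. Integrating forwards gives (a), and integrating backwards gives (b).

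For a generator $f_a\in\hat\sA$, the function $\iota^*f_a$ is $f_a'$ plus terms of lower weight. These lie in $\hat\sA'$ with the other charges inverted. So under the hypothesis of (c), the point $\iota(\tau p)$ satisfies an estimate as in (a); for $b^{-1}$ this follows from the estimate for $b$. Flowing backwards from it gives (c), after increasing $N$.
\end{proof}

\begin{corollary}\label{hered}
If $M_m$ is smooth, then so is $M(D_w)_m$ for every $w$. The masses $m$ for which $M_m$ is singular form a finite union of linear subspaces.
\end{corollary}

\begin{proof}
Any point of $\hat M'$ is moved into the domain of $\Theta$ by some $\tau$. So the first claim follows from Lemma \ref{good}. Together with localisation, it shows that $M_m$ is singular exactly when $m$ is the mass of a common zero of the charges of some $D_w$ with $M(D_w)_m$ singular. Translation by that zero identifies $M(D_w)_m$ with $M(D_w)_0$. This gives the second claim.
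\end{proof}

\begin{example}
Universal centralisers and the Coulomb branches of unframed $ADE$ quivers \cite{BFN2} are smooth. So is $M_m$ whenever the hypertoric variety $X$ is smooth, which is the setting of \cite[\S12]{BF}. To see this, localise, so that all weights vanish at the origin. The $\alpha_k$ are then part of a basis of $\Lambda^\vee$, and each reflection fixes them all or transposes two of them. On a larger lattice the datum becomes a product of data $(GL_r,\C^r)$ and a datum without weights. The Coulomb branches of the former are open in Hilbert schemes of points of $\C^2$. Finally, $M_m$ is the quotient of the product by a finite group which acts freely on the last factor.
\end{example}

\section{Twistor spaces}\label{tw}

\subsection{Definition}
For $x\in\R^3$ put $x_\C=x_2+ix_3$ and
\[
x(\zeta)=x_\C+2x_1\zeta-\bar x_\C\zeta^2,\qquad x_+(\zeta)=x_1-\bar x_\C\zeta .
\]
Extend $L$ by zero to $\hat\fa$, and view it as a map $\hat\fa\to\hat\fa^*$. Glue two copies of $\C\times\hat M$ by
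\begin{equation}\label{trans}
\tilde\zeta=1/\zeta,\qquad\tilde z=z/\zeta^2,\qquad\tilde t=t\,\zeta^{\sum\rho}\,e^{-Lz/\zeta}.
\end{equation}
Write $f^\dagger(\zeta)=\overline{f(-1/\bar\zeta)}$. The real structure $\sigma$ is defined by
\begin{equation}\label{real}
\tilde z=-z^\dagger,\qquad\tilde t\,t^\dagger=\prod_\gamma\gamma(z^\dagger)^{-n_\gamma\gamma}.
\end{equation}
Both formulae preserve (A) and (B). They are those of \cite[\S8.1]{BF}, except that the roots contribute the central sign $(-1)^{\sum_{\beta>0}\beta}$ to \eqref{real}. For monopoles of charge $k$ this is the familiar sign $(-1)^{k-1}$.

Fix $\um\in(\R^3)^J$. Imposing $m=\um(\zeta)$ and taking the affine quotient by $F$ gives a space $Z\to\PP^1$ with fibres $M_\zeta=M_{\um(\zeta)}$. \emph{We assume from now on that one fibre is smooth.} By Corollary \ref{hered}, all but finitely many are.

Let $Y$ be the orbit space of $F$ on the good points with $m=\um(\zeta)$. It is a complex manifold, possibly non-Hausdorff, with a real structure and a fibrewise $\sO(2)$-valued symplectic form. The map $Y\to Z$ is an isomorphism on the smooth fibres.

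The real sections of $Y$ with normal bundle $\sO(1)^{2n}$ form a pseudo-hyperk\"ahler manifold \cite{HKLR}. Let $\sD$ be the part on which the metric is positive. We call its points \emph{twistor lines}. The space $\sD$ is Hausdorff. Indeed, two lifts of a section to $\hat M$ over a disc differ by a holomorphic map to $F$, and such maps converge if they converge on the boundary.

Given $y\in\R^3\otimes\hat\fa$, factorise
\[
\gamma(y(\zeta))=u_\gamma v_\gamma,\qquad u_\gamma=a-\bar b\zeta,\quad v_\gamma=b+\bar a\zeta .
\]
If $\gamma(y)\ne0$, the zeros of $u_\gamma$ and $v_\gamma$ are antipodal. We call them \emph{special points} of $y$. Direct substitution gives
\begin{equation}\label{height}
\gamma(y_+)=|\gamma(y)|\ \text{ at the zero of }v_\gamma,\qquad \gamma(y_+)=-|\gamma(y)|\ \text{ at the zero of }u_\gamma .
\end{equation}
Since $v_\gamma^\dagger=-u_\gamma/\zeta$, the formula
\begin{equation}\label{abline}
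z=y(\zeta),\qquad t=t_0\,e^{Ly_+(\zeta)}\prod_\gamma v_\gamma^{-n_\gamma\gamma},\qquad|t_0|=1,
\end{equation}
is compatible with \eqref{trans} and \eqref{real}.

If all charges vanish on $y$, then the \emph{translation} $(z,t)\mapsto(z+y(\zeta),te^{Ly_+})$ is an isomorphism of twistor spaces which shifts the masses.

\subsection{The folded models}\label{folded}
Let $P$ be parabolic, and let $D_P$ consist of $\Delta_P$ and all the weights. For each $P$-invariant $\Sigma\subset\Delta\setminus\Delta_P$ with $\Sigma\cap-\Sigma=\emptyset$, take the open subset of $\hat M(D_P)$ where no root outside $\Delta_P\cup\pm\Sigma$ vanishes. Give it the coordinates $(z,t\prod_{\beta\in\Sigma}\beta(z)^{-\beta})$. Glue two such charts where the roots in which they differ are nonzero. Applying the construction of $Y$ to the result, with \eqref{trans} and \eqref{real} unchanged, gives $Y^P$.

Near a root $\beta\notin\Delta_P$ these charts are the open sets $X_\pm\ne0$ of a surface $X_+X_-=\beta^2$. Thus $Y^P$ is a smooth model of the folded twistor space of \cite[\S12]{BF}. The multiplicity is $-2$ for the lines which pass through a chart with $\beta\in\Sigma$ near the zero of $v_\beta$. All lines that we construct do so. For $P=\{1\}$ the lines \eqref{abline} are of this kind, and differentiating $\log|t(0)|$ with respect to $y_1$ gives \eqref{GM}.

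\subsection{Regluing}
Fix disjoint closed annuli $A_i\subset\PP^1$, permuted by the antipodal map, and a point $\zeta_*$ outside them. Let $U$ be a relatively compact ball of given radius in a hyperk\"ahler manifold $N$, with given bounds on curvature and injectivity radius. The twistor space of $N$ is $N\times\PP^1$.

A \emph{regluing of size $\eta$} is a collection of fibre-preserving holomorphic symplectic maps $\psi_i:U\times A_i\to N\times A_i$, compatible with the real structure, which move points by at most $\eta$. A section of the reglued space has two branches over $A_i$, one from each side, related by $\psi_i$.

\begin{lemma}\label{reglue}
There are $\eta_0,r_0,C_k$, depending only on the given data, such that the following holds for $\eta\le\eta_0$. For every $p$ in the ball of half the radius, exactly one real section through $(p,\zeta_*)$ stays within $r_0$ of $p$. It stays within $C_0\eta$ and is a twistor line. The resulting structure satisfies $|\nabla^k(\omega^\psi-\omega)|\le C_k\eta$. In every $C^k$-norm, the lines and $\omega^\psi$ are Lipschitz functions of finitely many derivatives of $\psi$ and $\omega$.
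\end{lemma}

\begin{proof}
Cauchy estimates bound the derivatives of $\psi_i-\mathrm{id}$, and of the difference of two regluings, by their $C^0$-norms. Interpolate along geodesics between $\mathrm{id}$ and $\psi_i$, with cut-off functions chosen symmetrically. This identifies the reglued space with a product. Its real structure is the standard one, and its complex structure and $2$-form are within $C_k\eta$ of the standard ones.

Write sections as $\exp_pX(\zeta)$. At $\eta=0$, $X=0$, the Cauchy--Riemann equation together with evaluation at $\zeta_*$ linearises to $(\bar\partial,\mathrm{ev}_{\zeta_*})$ on real sections of $\sO(1)^{2n}$. This operator is invertible and independent of $p$. The implicit function theorem with parameters, in H\"older spaces, gives all the claims.
\end{proof}

\subsection{The inductive statement}
Let $\sC$ be the space of sections of $(\hat\fa_\C\otimes\sO(2))/W$, with the supremum over $\zeta$ of the distance between orbits. Write $|\cdot|$ for the distance to zero. The $z$-component of a section $\ell$ is a point $c(\ell)\in\sC$.

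The map $y\mapsto y(\zeta)$ embeds $(\R^3\otimes\hat\fa)/W$ in $\sC$. It is bi-Lipschitz, because finitely many quadratic polynomials cannot be small, relative to their norms, on sets which cover $\PP^1$. We call $w\in\R^3\otimes\hat\fa$ \emph{regular} if no charge vanishes on it.

\begin{definition}
Let $w$ be regular, and let $\ell_j$ be real sections with $c(\ell_j)/R_j\to w$ and $R_j\to\infty$. Away from the special points of $w$, represent $\ell_j$ by $(z,t)$ with $z/R_j\to w(\zeta)$. The sequence is \emph{standard} if, for $\zeta\in\C$:
\begin{itemize}
\item[(S1)] the $T$-component of $R_j^{-1}\log|t|$ tends to $\re Lw_+$, locally uniformly away from the special points;
\item[(S2)] for a lift of $\ell_j$ to $\hat M$ over a small disc about a special point, $t\prod v_\gamma^{n_\gamma\gamma}$ has winding number zero on the boundary, for large $j$.
\end{itemize}
\end{definition}

Call $(D,\um)$ \emph{massless} if all charges vanish on some $(x,\um)$. Let $s$ range over $\R$ in this case, and over $[1,\infty)$ otherwise. Write $\sD_s$ for the space of twistor lines with masses $s\um$. We use $\|\cdot\|$ also for $2$ plus the norm in an affine embedding of $M$.

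\begin{theorem}\label{ind}
There are connected components $\sM_s\subset\sD_s$, whose union is open in $\bigcup\sD_s$ and is mapped properly by $c$, with the following properties. All constants are independent of $s$.
\begin{itemize}
\item[(P1)] $\sM_s$ is complete and has bounded geometry. Evaluation at $\zeta$ is a biholomorphism onto each smooth fibre.
\item[(P2)] $c$ is within bounded distance of $(\bx,s\um)$, for a quasi-isometry $\bx:\sM_s\to(\R^3\otimes\fa)/W$.
\item[(P3)] $\log\|\ell(\zeta)\|\le C(1+|c(\ell)|)$ for $\ell\in\sM_s$ and $|\zeta|\le2$.
\item[(P4)] Every sequence $\ell_j\in\sM_{s_j}$ with $R_j\to\infty$ and $c(\ell_j)/R_j\to w$ regular is standard.
\end{itemize}
\end{theorem}

If there are no charges, the lines \eqref{abline} form the flat manifold $(\R^3\times S^1)^n$, and the theorem holds. The next two sections carry out an induction on the number of charges.

\section{Twistor lines near infinity}\label{inf}

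\subsection{Local families}
Fix $y=(x,s_y\um)$ with $s_y\ge0$, and put $D'=D_y$. By Corollary \ref{hered}, the fibres for $D'$ are smooth wherever those for $D$ are. Assume Theorem \ref{ind} for $D'$. Put $s'=s-Rs_y$. This is an admissible parameter, because $D'$ is massless if $s_y>0$. Let
\[
U=\{p\in\sM'_{s'}:|c(p)|<\delta R\}.
\]

\begin{proposition}\label{local}
Let $0<\theta<1$. For small $\delta$ and large $R$ there is an open embedding $\Phi=\Phi_{y,R}:U\to\sD_s$, continuous in $s$. Its lines satisfy \textup{(P3)}, and
\begin{gather}
c(\Phi(p))=Ry+c(p)+O(1),\label{e1}\\
|\nabla^k(\Phi^*\omega-\omega')|\le C_k(1+|c(p)|)/R,\label{e2}\\
|\nabla^k(\Phi^*\omega-\omega^y)|\le C_ke^{-\theta A(y)R}.\label{e3}
\end{gather}
Here $\omega^y$ is induced by a family of twistor lines of $Y^{W_y}$, and $A(y)=\infty$ if $W_y=W$.
\end{proposition}

\begin{proof}
\emph{The cover.} Call a charge \emph{far} if it is not in $D'$, and factorise $\gamma(Ry(\zeta))=u_\gamma v_\gamma$ for these. Choose small disjoint discs $B_i$ about the special points $\zeta_i$, symmetrically under the antipodal map. Let $B_0$ be the complement of smaller discs. Arrange that the fibres over the annuli $A_i=B_0\cap B_i$ and over $\zeta_*\in B_0$ are smooth. Let $I_i^+$ and $I_i^-$ be the sets of far charges with $v_\gamma(\zeta_i)=0$ and with $u_\gamma(\zeta_i)=0$, respectively. Let $I_i^0$ consist of the other far charges.

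We work on the part of $\sM'_{s'}\times\PP^1$ where $|c|<2\delta R$, with coordinates $(z',t')$. Put
\[
z=Ry(\zeta)+z',\qquad\phi_\gamma=\gamma(z)/\gamma(Ry(\zeta)).
\]
Over $B_0$ we have $\phi_\gamma=1+O(|z'|/R)$. Define a map $\Psi_0$ to $Y$ over $B_0$ by
\[
t=t'\,e^{RLy_+}\prod_{\gamma\ \mathrm{far}}\bigl(v_\gamma\phi_\gamma^{1/2}\bigr)^{-n_\gamma\gamma}.
\]
It is composed of a translation, a twist and a localisation, so it is a symplectic local biholomorphism. It respects \eqref{trans}. It also respects \eqref{real}, because $(v_\gamma/\zeta)\,v_\gamma^\dagger\,\phi_\gamma=\gamma(z^\dagger)$.

\emph{The folded regluing.} Over $A_i$ let $g_i$ be the twist by
\[
\prod_{I_i^+}\phi_\gamma^{n_\gamma\gamma/2}\prod_{I_i^-}\phi_\gamma^{-n_\gamma\gamma/2}=\exp dH_i .
\]
Here $H_i$ is $W'$-invariant and $dH_i=O(|z'|/R)$. By (P2), $z'$ varies by a bounded amount on a unit ball of $\sM'_{s'}$. So $H_i$ oscillates there by $O((1+|c(p)|)/R)$, and the same bound holds for its Hamiltonian vector field. Hence $(g_i)$ is a regluing of this size.

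The map $\Psi_0g_i^{-1}$ is given by
\begin{equation}\label{oneloop}
t\prod_{I_i^+}\gamma(z)^{n_\gamma\gamma}=\tau\,t'\prod_{I_i^0}\phi_\gamma^{-n_\gamma\gamma/2},\qquad
\tau=e^{RLy_+}\prod_{I_i^+}u_\gamma^{n_\gamma\gamma}\prod_{I_i^-\cup I_i^0}v_\gamma^{-n_\gamma\gamma}.
\end{equation}
The right-hand side defines a map $\Xi_i$ on the whole disc $B_i$.

Over $B_i$, localisation replaces $D$ by $D_{y(\zeta_i)}$, whose far charges are $I_i^+\cup I_i^-$. By \eqref{height} there is $\nu_i\in\hat\Lambda$, close in direction to $\re y_+(\zeta_i)$, which is positive on $I_i^+$, negative on $I_i^-$ and zero on $D'$. So \eqref{oneloop} says that $\Psi_0g_i^{-1}=\iota\,\Xi_i$, where $\iota$ is the map of \S\ref{toda} for $D_{y(\zeta_i)}$ and $\nu_i$.

The root factors of $\iota$ define the chart $\Sigma=\Delta\cap I_i^+$ of $Y^{W_y}$. The weight factors define an open embedding into this chart, by the case $q=0$ of \S\ref{toda}. Thus the space reglued by $(g_i)$ maps to $Y^{W_y}$ by a local biholomorphism. Lemma \ref{reglue} gives $\omega^y$.

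\emph{The true regluing.} From each antipodal pair choose $\zeta_i$ with $|\zeta_i|\le1$, and put $\Psi_i=\Theta\,\Xi_i$. Define the other $\Psi_i$ by the real structure. We check that $\Theta$ is defined here.

Since $L(\cdot,\beta^\vee)=\frac12L(\beta^\vee,\beta^\vee)\beta$, equation \eqref{height} gives $q(\tau)\le e^{-\theta'A(y)R}$ on $B_i$ for some $\theta'>\theta$, if the discs are small. On the other hand, $\tau^{-1}\Xi_i$ has norm at most $e^{C\delta R}$ in $M'$, by (P3). It has a lift to $\hat M'$ with a bound of the same form. Indeed, the infimum of $\|\cdot\|$ over an $F$-orbit is semialgebraic and bounded over bounded subsets of $M'$, so it grows polynomially. Hence Proposition \ref{chart} applies if $\delta$ is small.

By part (c) of that proposition, $\Psi_0=\Psi_i\psi_i$ over $A_i$. The maps $\tau^{-1}\Xi_i\psi_i$ and $\tau^{-1}\Xi_ig_i$ differ by at most $e^{(C\delta-\theta'A(y))R}$ in the affine embedding.

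We convert this into a bound for the metric $g'$. By (P3) and Cauchy estimates, the coordinate functions have gradients at most $e^{C\delta R}$. The form $\Omega$ is algebraic, and it identifies vectors with covectors isometrically up to a bounded factor. Hence also $g'\le e^{C\delta R}g_{\mathrm{Eucl}}$. The fibres over $A_i$ form a smooth closed semialgebraic family. At a point of norm $K$, such a fibre is a graph of bounded slope over a ball of radius $K^{-C}$ in its tangent space. It follows that $\psi_i$ and $g_i$ are at $g'$-distance at most $e^{-\theta A(y)R}$, for small $\delta$.

\emph{Conclusion.} Apply Lemma \ref{reglue} to $(\psi_i)$, and map the resulting lines to $Y$ by the $\Psi_i$. This defines $\Phi$ and proves \eqref{e2} and \eqref{e3}. The map $\Phi$ is injective, since $\Psi_0$ is injective over $\zeta_*$. By Proposition \ref{chart}(a) for generators with $\lambda_a=0$, the map $\Theta$ moves $z$ by an exponentially small amount. This gives \eqref{e1}. The bound (P3) holds on a curve in $B_0$ enclosing $\{|\zeta|\le2\}$, by the formula for $\Psi_0$. It holds inside by the maximum principle.
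\end{proof}

\subsection{Recognising the lines}

\begin{lemma}\label{std}
Let $w$ be regular, and let $\ell_j$ be real sections with $c(\ell_j)/R_j\to w$ and $R_j\to\infty$.
\begin{itemize}
\item[(a)] If $\ell_j$ lies in the image of $\Phi_{y,R_j}$, then the sequence is standard.
\item[(b)] If the sequence is standard, then $\ell_j=\Phi_{w,R_j}(p_j)$ for large $j$, with $|c(p_j)|=o(R_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\ell_j=\Phi(p_j)$. By (P4) for $D'$, the sequence $p_j$ is standard with limit $w-y$. The same is true of every sequence within bounded distance of $p_j$. In each chart, $\ell_j$ is represented by a section within bounded distance of $p_j$. So its coordinate $t'$ satisfies (S1). The homotopy to $p_j$ along geodesics shows that $t'$ satisfies (S2).

Away from the special points of $w$ all charges are large. There $\Psi_i$ agrees with \eqref{oneloop} up to $o(1)$ in the coordinates $(z,\log t)$, by Proposition \ref{chart}(c). This gives (S1) for $t$. For $\gamma\in I_i^+$, the only zero of $\gamma(w(\zeta))$ in $B_i$ is that of the factor $v_\gamma$ belonging to $w$. For the other far charges this factor has no zero in $B_i$. So \eqref{oneloop} also gives (S2).

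(b) Use the construction above with $y=w$, so that $\sM'$ is flat. Over $B_0$ we have $\ell_j=\Psi_0(z',t')$, where $z'$ and $\log|t'|$ are $o(R_j)$. Over $B_i$ choose a lift to $\hat M$. After multiplying it by a holomorphic map to $F$, the estimate for $\log|t'|$ holds on $\partial B_i$ for the $F$-component as well.

On $\partial B_i$ the function $\tau^{-\nu_i}b(\ell_j)$ equals $t'^{\nu_i}(1+o(1))$. By (S2) it has winding number zero, so $b(\ell_j)$ has no zeros in $B_i$. All $\tau^{-\lambda_a}f_a(\ell_j)$ are therefore holomorphic on $B_i$. By the maximum principle they are at most $e^{o(R_j)}$. Proposition \ref{chart}(b),(c) now show that $\ell_j$ comes from a real section of the reglued space, with $z'$ and $\log|t'|$ of size $o(R_j)$.

The jumps of this section over the annuli tend to zero. The universal cover of the flat twistor space is the vector bundle $\sO(1)^{2n}$, which has $H^1=0$. So the section is within $o(1)$ of a flat twistor line. The uniqueness in Lemma \ref{reglue} finishes the proof.
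\end{proof}

In particular, two standard sequences with the same masses and the same limit are eventually joined by paths in $\sD$ along which $c/R_j\to w$.

\subsection{Two reductions}\label{red}
Let $\fz\subset\fa$ be the common kernel of the roots and the $\alpha_k$. The charges define a datum $D_1$ on $\Lambda/(\Lambda\cap\fz)$, with torus $T_1\subset T$. Split $\fa$ orthogonally with respect to $L$. The covering $L\fz_\C\times T_1\to T$ presents $Y$ as a quotient of the fibre product of $Y(D_1)$ with the twistor space of $\R^4\otimes\fz$. The covering group $\Gamma$ acts by a cocompact lattice of translations on one copy of $\fz$, and by constant unitary twists on $Y(D_1)$.

Such twists preserve standard sequences. By Lemma \ref{std} they preserve $\sM_s(D_1)$. So Theorem \ref{ind} for $D_1$ gives it for $D$, with
\begin{equation}\label{split}
\sM_s=\bigl((\R^4\otimes\fz)\times\sM_s(D_1)\bigr)/\Gamma .
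\end{equation}
Moreover, translation reduces the massless case to $\um=0$.

\emph{Until the end of \S\ref{fill} we assume that $\fz=0$, and that either $\um=0$ or $D$ is not massless.} If $\um=0$ we omit $s$. Now $D_y$ has fewer charges than $D$ for every $y=(x,s_y\um)\ne0$, so Proposition \ref{local} applies in all directions.

\subsection{Patching}
Let $\sC_{y,R}\subset\sC$ be the open ball of radius $\delta'R$ about $Ry$, where $\delta'$ is small compared with $\delta$. Let $\sF_{y,R}$ be the set of lines in the image of $\Phi_{y,R}$, for any $s$, with $c\in\sC_{y,R}$. By \eqref{e1}, the map $c:\sF_{y,R}\to\sC_{y,R}$ is proper. So $\sF_{y,R}$ is open and closed among the twistor lines over $\sC_{y,R}$.

\begin{lemma}\label{patch}
Fix $y$ and $\tilde y$. For large $R$ and $\tilde R$, the families $\sF_{y,R}$ and $\sF_{\tilde y,\tilde R}$ agree over the intersection of the balls of half the radii.
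\end{lemma}

\begin{proof}
Suppose that $\ell_j$ lies over this intersection, in the first family but not in the second, with $R_j\to\infty$. We may assume that $\tilde R_j/R_j$ and $c(\ell_j)/R_j$ converge. Choose a regular $w$ very close to the latter limit, with the same masses.

By (P2) for $D_y$, a path in $\sF_{y,R_j}$ joins $\ell_j$ to a line $\ell_j'$ with $c(\ell'_j)/R_j\to w$, and it stays over $\sC_{\tilde y,\tilde R_j}$. The second family also contains a sequence $\ell''_j$ with this limit and the same masses. By Lemma \ref{std}, $\ell_j'$ and $\ell_j''$ are joined by a path over $\sC_{\tilde y,\tilde R_j}$. The second family is open and closed over this ball, so it contains $\ell_j$. This is a contradiction.
\end{proof}

Cover the unit sphere of $\{(x,s\um):s\ge0\}$ by finitely many balls $\sC_{y,1}$, shrunk to a quarter of their radii. For large $R_0$, let $\sF$ be the set of lines with $|c|>R_0$ which belong to one of the corresponding $\sF_{y,R}$ over its half ball. It is open. By Lemma \ref{patch}, $c$ maps it properly to $\{|c|>R_0\}$.

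Fix a smooth fibre $M_{\zeta_0}$ with $|\zeta_0|\le1$, and let $e$ be evaluation at $\zeta_0$. It is a local diffeomorphism on $\sD_s$. Let $\varphi$ be the squared distance from a generic point in an affine embedding of $M_{\zeta_0}$. This is a strictly plurisubharmonic Morse exhaustion. Its indices are at most $2n$, so the sets $\{\varphi>a\}$ are connected.

\begin{lemma}\label{degree}
For large $a$, locally uniformly in $s$, the map $e:\sF_s\to M_{\zeta_0}$ is a diffeomorphism over $\{\varphi>a\}$. Moreover $\varphi\circ e\to\infty$ as $|c|\to\infty$.
\end{lemma}

\begin{proof}
Let $\ell_j\in\sF$ with $s_j$ bounded, $R_j=|c(\ell_j)|\to\infty$ and $c(\ell_j)/R_j\to y$. By Lemma \ref{patch}, $\ell_j=\Phi_{y,R_j}(p_j)$ with $|c(p_j)|=o(R_j)$. If $y(\zeta_0)\ne0$, then $z(\zeta_0)\to\infty$. Otherwise $\zeta_0$ is special. We can choose its $\nu$ in $\Lambda$ with $L(\re y_+(\zeta_0),\nu)>0$. Proposition \ref{chart}(a) then shows that $b(e(\ell_j))$ grows exponentially in $R_j$. Hence $e$ is a finite covering over $\{\varphi>a\}$ for large $a$.

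To find the degree, suppose that $e(\ell_j)$ is the point with $t=1$ and $\fa_\C$-coordinate $jz_0$, for a generic $z_0$. These points have norm polynomial in $j$, and $R_j\geq j/C$. So the second case above does not occur. Thus any limit $w$ of $c(\ell_j)/j$ is finite and satisfies $w(\zeta_0)=z_0$. It is regular, and (S1) gives $\re w_+(\zeta_0)=0$. These two equations determine $w$. Since $e$ is injective on $\sF_{w,j}$ (take $\zeta_*=\zeta_0$), the degree is one.
\end{proof}

\section{Completions}\label{fill}

A \emph{filling} is a continuous section $p\mapsto\ell_p\in\sD_s$ of $e$ over all of $M_{\zeta_0}$ which agrees with $\sF_s$ outside a compact set. There is at most one, and its image is a connected component of $\sD_s$. We now prove that fillings exist.

\subsection{The massless case in rank at least two}
On a hyperk\"ahler manifold, let $\Box_Xf$ be the trace of the Hessian of $f$ on the quaternionic line through a tangent vector $X$. For any one complex structure $I$, and a complex structure $J$ anticommuting with it, this is a positive multiple of the sum of the Levi forms on $X$ and $JX$. Functions with $\Box_Xf\geq0$ for all $X$ are quaternionic plurisubharmonic in the sense of \cite{AV}.

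Suppose that $h$ is holomorphic for some complex structure. Then $|h|^2$ is such a function. So is $|dh|^2$, because the curvature terms cancel:
\[
R(X,IX)+R(JX,IJX)=0 .
\]

\begin{lemma}\label{max}
Let $n\ge2$, and let $\{a<\varphi\le a'\}$ carry a hyperk\"ahler metric compatible with its complex structure. If $\Box_Xf\ge0$ for all $X$, then $\sup f=\max_{\varphi=a'}f$.
\end{lemma}

\begin{proof}
We have $\Box_X\varphi>0$. Let $a''>a$ be a regular value, and let $\epsilon>0$. The maximum of $f+\epsilon\varphi$ on $\{a''\le\varphi\le a'\}$ is not attained in the interior. Suppose that it is attained on $\varphi=a''$. Then this point is critical for $f+\epsilon'\varphi$, for some $\epsilon'\ge\epsilon$. The Hessian of this function is nonpositive on the tangent hyperplane. Since $n\ge2$, the hyperplane contains a quaternionic line, which is a contradiction. Now let $\epsilon\to0$ and $a''\to a$.
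\end{proof}

\begin{proposition}
If $\um=0$ and $n\geq2$, then a filling exists.
\end{proposition}

\begin{proof}
Here all fibres are smooth, and $Y=Z$. We sweep inwards through the level sets of $\varphi$, as in the proof of Hartogs' theorem in \cite{MP}. Let $a$ be the infimum of the numbers for which the section extends over $\{\varphi>a\}$. Suppose that $a$ is finite, and fix $a'>a$.

Let $h$ be an affine coordinate of $\ell_p(\zeta)$, with $|\zeta|\le2$. It is holomorphic in $p$ for the complex structure $\zeta$. Lemma \ref{max} gives
\begin{equation}\label{apriori}
|h|+|dh|\le C\qquad\text{on }\{a<\varphi\le a'\}.
\end{equation}
By Montel's theorem and reality, these lines form a precompact set of sections. Using $\Omega$ as in Proposition \ref{local}, we also see that the differential of $p\mapsto\ell_p(\zeta)$ and its inverse are uniformly bounded.

Let $\ell$ be a limit of such lines, with normal bundle $N$. Then $N$ has a $4n$-dimensional space of real sections which evaluates isomorphically at every $\zeta$. So $N$ is globally generated of degree $2n$, and these are all of its real sections. None of them vanishes at an antipodal pair. Hence $H^0(N(-2))=0$ and $N\simeq\sO(1)^{2n}$. The metric at $\ell$ is nondegenerate and is a limit of positive metrics. Therefore $\ell\in\sD$.

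Let $\varphi(p)=a$. By the index bound, $p$ lies in the closure of $\{\varphi>a\}$, and it has arbitrarily small neighbourhoods which meet this set in a connected set. The local inverse of $e$ through a limit line over $p$ therefore agrees with our section. So the section extends continuously to $\{\varphi\geq a\}$. As $e$ is a local homeomorphism, it extends to a neighbourhood of this set. This contradicts the choice of $a$.
\end{proof}

\subsection{The massless case in rank one}
Let $\Lambda=\Z$ and $\um=0$. If there are no roots, smoothness forces a single weight $\pm1$. The lines \eqref{abline} are then those of the Taub-NUT metric. They are standard, so they provide the filling.

Otherwise the positive root is $\beta\in\{1,2\}$. Put $r=\sum(\alpha_k)_+-\beta$. If $r\ge0$, Proposition \ref{basis} gives the singular surface $X_1^2-wX_2^2=\pm4w^{r+1}$, where $w=z^2$. Three cases remain.

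\emph{The case $\beta=1$, without weights.} The ring is generated by $z^2$, $t+t^{-1}$ and $(t-t^{-1})/z$. We may scale to $L=2$. We use the following facts about strongly centred $SU(2)$-monopoles of charge two \cite[Chapters 5--7]{AH}, \cite{Hit,Hur}.
\begin{itemize}
\item Their moduli space has twistor space $Y$, with real structure $\tilde tt^\dagger=\pm1$, and $e$ is bijective on it.
\item A twistor line consists of a spectral curve $C$ and a trivialisation $t$ of the bundle with transition function $e^{-2z/\zeta}$. The bundles given by $e^{-\lambda z/\zeta}$, $0<\lambda<2$, are nontrivial on $C$.
\item Near infinity $C$ is elliptic, and its rescalings converge to pairs $z=\pm w(\zeta)$.
\end{itemize}
We show that such a divergent sequence is standard.

The class $\chi=[d\log t/2\pi i]\in H^1(C,\Z)$ is primitive, for otherwise a root of $t$ would trivialise one of the excluded bundles. The real structure acts freely on $C$. So $H_1(C,\Z)$ has a basis of eigenvectors with opposite eigenvalues. Both $\chi$ and the vanishing cycle are primitive eigenvectors. Hence the winding number $a$ of $t$ about the zero of $v_\beta$ is $0$ or $\pm1$.

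The differential $d\log t$ is determined by this period and by its polar part, which is that of $2\,d(z/\zeta)$. Since the period is bounded, $R^{-1}d\log t\to2\,dw_+$. Together with $|\tilde tt^\dagger|=1$ this gives (S1). By \eqref{height}, $|t|$ is large on a small circle about the zero of $v_\beta$. The holomorphic function $(t-t^{-1})/z$ has winding number $a-1\geq0$ on this circle. So $a=1$, which is (S2).

Write $t=e^hv_\beta/u_\beta$ between the two special points. Then $\tilde tt^\dagger=-\exp(h+h^\dagger-2z/\zeta)$. The exponent is constant and invariant under $\dagger$, hence real. So the sign is $-1$, as in \eqref{real}. By Lemmas \ref{std} and \ref{patch}, the monopole moduli space provides the filling.

\emph{The case $\beta=2$, without weights.} This is the free quotient of the first case by $t\mapsto-t$.

\emph{The case $\beta=2$, with weights $\pm1$.} The ring, the twistor space and its real structure are those of the first case. Standard sequences are also standard for the first case. So the same family is a filling.

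\subsection{Masses}

\begin{proposition}
If $D$ is not massless, then a filling exists for every $s\ge1$, and it depends continuously on $s$.
\end{proposition}

\begin{proof}
For large $s$ the condition $|c|>R_0$ is automatic. Then $e$ is proper on $\sF_s$, and $\sF_s$ is a filling by Lemma \ref{degree}. The map $(e,s)$ is a local diffeomorphism and $\sF$ is open. So the set of $s$ which admit a filling is open, and the filling is continuous in $s$. We show that this set is closed.

The scaling $(z,t)\mapsto(z/s,\,t\,s^{\sum\rho/2})$ replaces $(L,s\um)$ by $(sL,\um)$. After it, the two halves of $Y_s$ do not depend on $s$. Only their gluing changes, by the Hamiltonian flow of a multiple of $L(z,z)/\zeta$.

Take $|\zeta_0|<1$. Let $s_j\to s_\infty$ admit fillings $\ell_{p,j}$. Put $K=\{\varphi<a'\}$, where $a'$ is so large that a collar of $\partial K$ is covered by $\sF$. The functions $|h|^2$ and $|dh|^2$ are subharmonic, so \eqref{apriori} holds on $K$ uniformly in $j$. The metrics are thus uniformly equivalent K\"ahler metrics with a fixed volume form. By the Evans--Krylov estimates, a subsequence converges smoothly to a hyperk\"ahler metric on $K$. The lines converge to a holomorphic map $\pi:K\times\PP^1\to Z_{s_\infty}$ from its twistor space. This map is symplectic on the smooth fibres. Over the collar it lifts to $Y_{s_\infty}$. It remains to lift it everywhere.

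Fix a large $j$. Reglue $K\times\PP^1$ along the unit circle, by the flow which changes $s_\infty$ into $s_j$, with its Hamiltonian pulled back by $\pi$. Shrink $K$ slightly. Lemma \ref{reglue}, with $\zeta_*=\zeta_0$, gives lines $\ell'_p$ for $p\in K$. On the collar, $\pi\ell'_p$ is the image of $\ell_{p,j}$ in $Z_{s_j}$, by local uniqueness. Both families are real analytic in $p$, so this holds on all of $K$.

Over each half of $\PP^1$, the rule $\ell'_p(\zeta)\mapsto\ell_{p,j}(\zeta)$ defines a local diffeomorphism $\tilde\pi$ into $Y$ which lifts $\pi$. It is holomorphic and symplectic off the singular fibres, hence everywhere. Therefore it commutes with the Hamiltonian flow. So its two halves also match for the gluing with parameter $s_\infty$. The sections $\tilde\pi(p,\cdot)$ give the filling for $s_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ind}]
Let $\sM_s$ be the image of the filling. The union of these manifolds agrees with $\sF$ outside a compact set. So $c$ is proper on it. Bounded geometry and completeness follow from \eqref{e2} and Lemma \ref{patch}. Lemma \ref{degree} and reality show that evaluation onto each smooth fibre is a proper local biholomorphism of degree one. This proves (P1).

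Define $\bx$ through \eqref{e1} and (P2) for the data $D_y$, choosing one local family at each point. It is coarsely Lipschitz and coarsely onto. By Lemma \ref{patch}, two points far out with nearby values of $\bx$ lie in one local family. They are therefore at bounded distance. Both spaces are length spaces, so $\bx$ is a quasi-isometry. This proves (P2). Properties (P3) and (P4) follow from Proposition \ref{local} and Lemma \ref{std}(a).
\end{proof}

\section{The asymptotic behaviour of the metric}\label{asym}

We now prove the theorem of the introduction. Theorem \ref{ind} holds for all data with a smooth fibre, so Proposition \ref{local} applies to every $y$. By Lemma \ref{std} and (P4), the image of $\Phi_{y,R}$ lies in $\sM_s$ if $\delta$ is small and $R$ is large. By \eqref{e2} and (P2), it contains all points of $\sM_s$ with $c$ within $\delta'R$ of $Ry$, for some $\delta'>0$.

\emph{Parts \textup{(3)} and \textup{(4)}.} Part (3) is \eqref{e3}. The convergence in (4) is \eqref{e2}, with $y=(x,\um)$ and $R=s$. The uniformity is part of Theorem \ref{ind} and of the proof of (2) below.

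\emph{Part \textup{(1)}.} Bounded geometry and (P2) give the volume growth. Any limit of the rescaled distance functions is a length metric $d_\infty$ on $(\R^3\otimes\fa)/W$, bi-Lipschitz to the flat one. Let $w$ be a small vector on which all charges of $D_y$ vanish. By \eqref{e2}, and by \eqref{split} for $D_y$,
\[
d_\infty(y,y+w)=(1+O(|w|))\,L(w,w)^{1/2}.
\]
A Lipschitz curve is almost everywhere tangent to the stratum of the arrangement in which it lies. So its lengths for the two metrics agree, and $d_\infty$ is the flat metric.

\emph{Part \textup{(2)}.} We use induction on the number of charges, uniformly in $s$. We include in the claim that the comparison map changes $c$ by $O(e^{-\epsilon_0d})$. We also allow $P=W$, with the identity map. The claim is local, so the reductions of \S\ref{red} apply.

Cover the directions by finitely many local families. Choose each $\delta$ so small that Lemma \ref{reglue} applies to $(g_i)$ on balls of the radius already found for $D_y$. A point as in (2) is $\Phi_{y,R}(p')$ for one of these $y$, with $R\ge d/C$. The far roots have size at least $R/C$ at $x$. So $\Delta_P$ lies in $D'=D_y$ if $\epsilon_0$ is small. After decreasing $\epsilon_0$ again, $p'$ satisfies the hypothesis of (2) for $D'$, with minimum at least $d/2$.

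By induction, a ball about $p'$ carries a second hyperk\"ahler structure, coming from $Y^P(D')$. It is exponentially close in $d$ to $\omega'$, and so are the curves $c$. Reglue both twistor spaces by the flows of the functions $H_i$. The differentials $dH_i$ are bounded, so the two pullbacks of $H_i$ are exponentially close. Their fibrewise differentials have bounded derivatives of all orders. By interpolation, the two regluings are exponentially close in every $C^k$, with half the exponent. By Lemma \ref{reglue}, so are the two resulting hyperk\"ahler structures.

The first of these is $\omega^y$, which is exponentially close to $\Phi^*\omega$ by \eqref{e3}. The second comes from $Y^P(D)$. Indeed, $\Psi_0$ maps each chart $\Sigma$ of $Y^P(D')$ locally biholomorphically to the chart $\Sigma$ of $Y^P(D)$, and \eqref{oneloop} maps it to the chart $\Sigma\cup(\Delta\cap I_i^+)$.

Holomorphic maps from a ball to $\hat\fa_\C/W$ with image of bounded diameter are uniformly H\"older on a smaller ball. Also, $\Theta$ moves $z$ by an exponentially small amount. So the curves $c$ remain exponentially close. This completes the induction.

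Finally let $P=\{1\}$. We claim that the comparison lines are those of \eqref{abline}. If $W$ is trivial, these are the lines of the toric hyperk\"ahler manifold \cite{BD}. That manifold is $\sM$, because its lines are standard. For the inductive step, consider the line \eqref{abline} for $D$ with parameter $Ry+y'$. In each chart it is the line \eqref{abline} for $D'$ with parameter $y'$, twisted by a function $1+O(\delta)$. Hence it is one of the lines singled out by Lemma \ref{reglue}. The theorem is proved.\qed

\begin{remark}\label{cover}
The regions in (2) cover the set where $\max_\beta|\beta(x)|$ is large. Take $d_0=1/\epsilon_0$ and $d_{i+1}=Cd_i/\epsilon_0$, with $C$ large. Let $V_i$ be the span of the roots with $|\beta(x)|<d_i$. Then $V_i=V_{i+1}$ for some $i\le n$. Either $V_i$ contains all the roots, and they are all bounded at $x$, or $\Delta_P=\Delta\cap V_i$ satisfies the hypothesis of (2).
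\end{remark}

\begin{thebibliography}{99}
\bibitem{AV} S. Alesker and M. Verbitsky, \emph{Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry}, J. Geom. Anal. 16 (2006).
\bibitem{AH} M. Atiyah and N. Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.
\bibitem{BFM} R. Bezrukavnikov, M. Finkelberg, and I. Mirkovi\'c, \emph{Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices}, Compos. Math. 141 (2005).
\bibitem{B1} R. Bielawski, \emph{Monopoles and the Gibbons--Manton metric}, Comm. Math. Phys. 194 (1998).
\bibitem{B2} R. Bielawski, \emph{Monopoles and clusters}, Comm. Math. Phys. 284 (2008).
\bibitem{BD} R. Bielawski and A. Dancer, \emph{The geometry and topology of toric hyperk\"ahler manifolds}, Comm. Anal. Geom. 8 (2000).
\bibitem{BF} R. Bielawski and L. Foscolo, \emph{Hypertoric varieties, $W$-Hilbert schemes, and Coulomb branches}, arXiv:2304.08125.
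\bibitem{BFN} A. Braverman, M. Finkelberg, and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem{BFN2} A. Braverman, M. Finkelberg, and H. Nakajima, \emph{Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. 23 (2019).
\bibitem{BDG} M. Bullimore, T. Dimofte, and D. Gaiotto, \emph{The Coulomb branch of 3d $\mathcal N=4$ theories}, Comm. Math. Phys. 354 (2017).
\bibitem{CM} P. Crooks and M. Mayrand, \emph{Universal hyperk\"ahler implosion and the cotangent bundle of the basic affine space}, arXiv:2612.46919.
\bibitem{FKPRW} M. Finkelberg, J. Kamnitzer, K. Pham, L. Rybnikov, and A. Weekes, \emph{Comultiplication for shifted Yangians and quantum open Toda lattice}, Adv. Math. 327 (2018).
\bibitem{FKS} K. Fritzsch, C. Kottke, and M. Singer, \emph{Monopoles and the Sen conjecture: Part I}, arXiv:1811.00601.
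\bibitem{Hit} N. Hitchin, \emph{On the construction of monopoles}, Comm. Math. Phys. 89 (1983).
\bibitem{HKLR} N. Hitchin, A. Karlhede, U. Lindstr\"om, and M. Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. 108 (1987).
\bibitem{Hur} J. Hurtubise, \emph{$SU(2)$ monopoles of charge $2$}, Comm. Math. Phys. 92 (1983).
\bibitem{KWWY} J. Kamnitzer, B. Webster, A. Weekes, and O. Yacobi, \emph{Lie algebra actions on module categories for truncated shifted Yangians}, arXiv:2203.12429.
\bibitem{KS} C. Kottke and M. Singer, \emph{Partial compactification of monopoles and metric asymptotics}, arXiv:1512.02979.
\bibitem{MP} J. Merker and E. Porten, \emph{A Morse-theoretical proof of the Hartogs extension theorem}, J. Geom. Anal. 17 (2007).
\bibitem{Od} Y. Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.
\bibitem{PP} H. Pedersen and Y. S. Poon, \emph{Hyper-K\"ahler metrics and a generalization of the Bogomolny equations}, Comm. Math. Phys. 117 (1988).
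\bibitem{SS} B. Schroers and M. Singer, \emph{$D_k$ gravitational instantons as superpositions of Atiyah--Hitchin and Taub--NUT geometries}, Q. J. Math. 72 (2021).
\bibitem{Sen} A. Sen, \emph{A note on enhanced gauge symmetries in M- and string theory}, J. High Energy Phys. 09 (1997) 001.
\bibitem{Tel} C. Teleman, \emph{The r\^ole of Coulomb branches in 2D gauge theory}, J. Eur. Math. Soc. 23 (2021).
\bibitem{We1} B. Webster, \emph{Koszul duality between Higgs and Coulomb categories $\mathcal O$}, arXiv:1611.06541.
\bibitem{We2} B. Webster, \emph{On the geometry of Coulomb branches}, arXiv:2607.15177.
\end{thebibliography}
\end{document}
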